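# A short proof that every finite-index subgroup of SL(2,ℤ) is a Veech group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ellenberg and McReynolds proved that every finite-index subgroup of $\Gamma(2)$ containing $-I$ is the Veech group of a square-tiled surface. We give a short, elementary proof. It needs neither hypothesis, and so applies to every finite-index subgroup of $\mathrm{SL}_2(\mathbb Z)$.

## 1. Introduction

Let $F=\langle x,y\rangle$ be the free group of rank two, viewed as the fundamental group of the once-punctured square torus. A finite-index subgroup $H\le F$ defines a finite cover of this torus, called a *square-tiled surface* or *origami*. The group $\mathrm{SL}_2(\mathbb Z)=\mathrm{Out}^+(F)$ acts on conjugacy classes of subgroups of $F$. The stabilizer $\mathcal V(H)$ of the class of $H$ is the *Veech group* of $H$.

This is the definition used in [EM]. By Schmithüsen [S1], $\mathcal V(H)$ is also the group of derivatives of orientation-preserving affine diffeomorphisms of the punctured surface.

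> **Theorem.** For every finite-index subgroup $\Delta\le \mathrm{SL}_2(\mathbb Z)$ there is a finite-index subgroup $H\le F$ with $\mathcal V(H)=\Delta$.

### Previous results

Write $\Gamma(n)$ for the principal congruence subgroup of level $n$. Schmithüsen [S2] realized many congruence subgroups as Veech groups. Ellenberg and McReynolds [EM, Theorem 1.2] proved the Theorem when $-I\in\Delta\le\Gamma(2)$, using ideas of Diaz–Donagi–Harbater [DDH], Asada [A] and Thurston. They deduced that every curve over $\overline{\mathbb Q}$ is birational to a Teichmüller curve. See [C, §4.2] for a recent discussion. I know of no other proof of their theorem.

Their theorem refines Asada's congruence subgroup property for $\mathrm{Out}(F)$, which Bux, Ershov and Rapinchuk [BER] reproved in group-theoretic terms. Whether *every* finite-index subgroup of $\mathrm{SL}_2(\mathbb Z)$ is a Veech group is recorded as an open problem in [SW, §1].

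### What is new

The contribution is a simpler proof of the Ellenberg–McReynolds theorem, which also settles the general case. It has three steps.

1. One matrix identity gives an equivariant homomorphism $\rho$ from a subgroup of index four in $F$ to $\mathrm{PSL}_2(\mathbb Z)$.
2. Using $\rho$, we find a characteristic cover of the torus with a puncture whose stabilizer, once a base puncture is fixed, maps into $\Delta$.
3. We mark the base puncture and the $\Delta$-orbit of the second puncture by branching.

Step 2 is the new idea. The map $\rho$ is an explicit form of a map used in [A], [BER] and [EM]: pass from the four-punctured torus to the four-punctured sphere, then fill in one puncture. Marking points by branching is used in [DDH] and [EM]. The proof below quotes no result from these papers.

For comparison, the proof in [EM] has the following parts.

- It uses the Birman–Hilden theorem and the Birman exact sequence (Lemmas 2.1 and 3.2 there). We use a five-row table.
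- It constructs an auxiliary subgroup with prescribed normalizer, using a faithful action on cohomology and a large prime (Lemma 3.3). We need no such subgroup, because marking the base puncture controls all conjugating elements.
- It intersects four homology covers at four further large primes (Propositions 3.4 and 3.5). We use one abelian cover, of exponent 6.
- It transfers the result from the sphere back to the torus, subject to three conditions (Proposition 3.1). We work in $F$ throughout.

The only tools we need are Schreier's basis for a subgroup of a free group, elementary covering space theory, and intersection numbers on a surface.

## 2. The proof

For $f\in F$, let $[f]\in\mathbb Z^2$ be the column vector of exponent sums of $x$ and $y$. For $\gamma\in\mathrm{Aut}(F)$, let $\bar\gamma$ be the matrix satisfying $[\gamma(f)]=\bar\gamma[f]$. The commutator $c=xyx^{-1}y^{-1}$ is a loop around the puncture of the torus.

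Let $B\le\mathrm{Aut}(F)$ be generated by
$$
\alpha:(x,y)\mapsto(x,yx),\qquad \beta:(x,y)\mapsto(xy,y),\qquad \kappa:f\mapsto cfc^{-1}.
$$
All three fix $c$, so **every element of $B$ fixes $c$**. Their matrices are
$$
a=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad b=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad I.
$$
Since $a$ and $b$ generate $\mathrm{SL}_2(\mathbb Z)$,
$$
\mathcal V(H)=\{\bar\gamma:\ \gamma\in B,\ \gamma(H)\text{ is conjugate to }H\text{ in }F\}.
$$
Finally, put
$$
K=\{f\in F:[f]\equiv0 \bmod 2\},\qquad w=y^2xy^2 .
$$
The subgroup $K$ is characteristic of index four in $F$.

### Step 1. An equivariant homomorphism

**Lemma 1.** *There is a homomorphism $\rho:K\to\mathrm{PSL}_2(\mathbb Z)$ such that $\rho(wcw^{-1})=a^{-4}$ and*
$$
\rho(\gamma(k))=\bar\gamma\,\rho(k)\,\bar\gamma^{-1}\qquad(\gamma\in B,\ k\in K).\tag{1}
$$

*Proof.* The Schreier transversal $\{1,x,y,xy\}$ gives the free basis
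$$
x^2,\quad y^2,\quad xy^2x^{-1},\quad c^{-1},\quad xyxy^{-1}=c\cdot yx^2y^{-1}
$$
of $K$. Hence the first column of the following table is also a free basis. Define $\rho$ by the second column.

| $k$ | $\rho(k)$ | $\alpha(k)$ | $\beta(k)$ |
|---|---|---|---|
| $X=x^2$ | $a^{-2}$ | $X$ | $(xy)^2$ |
| $X'=yx^2y^{-1}$ | $a^{2}$ | $X'$ | $(yx)^2$ |
| $Y=y^2$ | $b^{-2}$ | $(yx)^2$ | $Y$ |
| $Y'=xy^2x^{-1}$ | $b^{2}$ | $(xy)^2$ | $Y'$ |
| $c$ | $1$ | $c$ | $c$ |

It suffices to check (1) on this basis for $\gamma=\alpha,\beta,\kappa$. For $\kappa$ it holds because $\rho(c)=1$. For $\alpha$ and $\beta$ it is clear at the six entries where $\gamma(k)=k$.

For the other four entries, put $t=a^2b^{-2}$. Since $(xy)^2=cX'Y$ and $(yx)^2=c^{-1}Y'X$, we have $\rho((xy)^2)=t$ and $\rho((yx)^2)=t^{-1}$. All four cases therefore follow from the identity
$$
ab^2a^{-1}=ba^{-2}b^{-1}=\begin{pmatrix}3&-2\\2&-1\end{pmatrix}=-t
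$$
and its inverse.

Finally, $xcx^{-1}=X(X')^{-1}c^{-1}$, so $\rho(xcx^{-1})=a^{-4}$. Since $w=YY'x$ and $\rho(YY')=1$, also $\rho(wcw^{-1})=a^{-4}$. ∎

### Step 2. A puncture with small stabilizer

Let $\Delta\le\mathrm{SL}_2(\mathbb Z)$ have finite index. Choose $n\ge1$ with $a^n\in\Delta$, and put $M=\Delta\cap\Gamma(4n)$. The subgroup
$$
\{h\in K:\ [h]\equiv0\bmod 4n,\ \text{ and }\rho(h)\text{ is represented by a matrix in }M\}
$$
has finite index in $F$. Let $N$ be a characteristic finite-index subgroup of $F$ contained in it, for example the intersection of all subgroups of the same index.

Let $\Sigma$ be the cover of the punctured torus with fundamental group $N$. Its punctures correspond to the double cosets
$$
v_f=Nf\langle c\rangle\qquad(f\in F).
$$
Since $B$ preserves $N$ and fixes $c$, it permutes the punctures by $\gamma v_f=v_{\gamma(f)}$, and it fixes $v_1$.

**Lemma 2.** *If $\gamma\in B$ fixes $v_w$, then $\bar\gamma\in\Delta$.*

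*Proof.* Write $\gamma(w)=hwc^i$ with $h\in N$, and let $g\in M$ represent $\rho(h)$. Then
$$
\gamma(wcw^{-1})=h\,(wcw^{-1})\,h^{-1}.
$$
Applying $\rho$ and Lemma 1 shows that $g^{-1}\bar\gamma$ commutes with $a^{-4}$ in $\mathrm{PSL}_2(\mathbb Z)$. It therefore fixes $\infty$, the only fixed point of the Möbius map $z\mapsto z-4$. So
$$
\bar\gamma=\varepsilon g a^j\qquad\text{with }\varepsilon=\pm1,\ j\in\mathbb Z.
$$

The equation $\gamma(w)=hwc^i$ also gives $\bar\gamma[w]\equiv[w] \pmod{4n}$. Here $[w]=(1,4)^{T}$ and $g\equiv I\pmod{4n}$, so the first coordinate reads
$$
\varepsilon(1+4j)\equiv1\pmod{4n}.
$$
Reducing modulo 4 gives $\varepsilon=1$, and then $n$ divides $j$. Hence $\bar\gamma=ga^j\in\Delta$. ∎

### Step 3. Marking punctures by branching

Let $D=\{\delta\in B:\bar\delta\in\Delta\}$, and let $S=Dv_w$ be the orbit of $v_w$.

The vector $[f]\bmod 4$ depends only on $v_f$. For punctures in $S$ it is nonzero modulo 2, because $[w]$ is. Thus $v_1,v_{x^2},v_{y^2}$ are three distinct punctures outside $S$. Label the punctures by
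$$
m(v)=\begin{cases}2&\text{if }v=v_1,\\ 3&\text{if }v\in S,\\ 6&\text{otherwise.}\end{cases}
$$
The labelling is $D$-invariant, and at least two punctures have label 6.

Let $e$ be the order of $c$ in $F/N$. A loop around the puncture $v=v_f$ of $\Sigma$ is represented by $fc^ef^{-1}$. Let $\lambda_v$ be its class in $N^{\mathrm{ab}}=H_1(\Sigma;\mathbb Z)$. **Define $H$** to be the preimage in $N$ of
$$
R=6N^{\mathrm{ab}}+\sum_v\mathbb Z\,m(v)\lambda_v .
$$
Since $N$ is finitely generated, $H$ has finite index in $F$. We claim that
$$
\lambda_v\text{ has order exactly }m(v)\text{ in }N/H=N^{\mathrm{ab}}/R.\tag{2}
$$
The order certainly divides $m(v)$. Join $v$ by an arc in $\Sigma$ to a different puncture $v'$ with label 6. Intersection with this arc, suitably oriented, is a homomorphism $N^{\mathrm{ab}}\to\mathbb Z$ sending $\lambda_v$ to $1$, $\lambda_{v'}$ to $-1$, and all other puncture classes to $0$. Since $m(v)$ divides 6, it maps $R$ into $m(v)\mathbb Z$. This proves (2).

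**Proof that $\Delta\subseteq\mathcal V(H)$.** Each $\delta\in D$ sends $\lambda_v$ to $\lambda_{\delta v}$ and preserves the labels. It therefore preserves $R$, and hence $H$.

**Proof that $\mathcal V(H)\subseteq\Delta$.** Suppose $u\gamma(H)u^{-1}=H$ with $\gamma\in B$ and $u\in F$. Then $h\mapsto u\gamma(h)u^{-1}$ induces an automorphism of $N/H$. Since $\gamma(c)=c$, it sends the loop around $v_f$ to the loop around $v_{u\gamma(f)}$. By (2),
$$
m(v_{u\gamma(f)})=m(v_f)\qquad\text{for all }f\in F.
$$
Taking $f=1$ gives $v_u=v_1$, so $u\in Nc^i$ for some $i$. Taking $f=w$ shows that the puncture
$$
v_{u\gamma(w)}=Nc^i\gamma(w)\langle c\rangle=\kappa^i\gamma\,v_w
$$
lies in $S$. So it equals $\delta v_w$ for some $\delta\in D$. Now $\delta^{-1}\kappa^i\gamma$ fixes $v_w$, and Lemma 2 gives $\bar\delta^{-1}\bar\gamma\in\Delta$. Hence $\bar\gamma\in\Delta$.

This proves the Theorem. ∎

## 3. Closed surfaces and Teichmüller curves

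The same subgroup $H$ gives the geometric results of [EM]. In particular, the further cover used in [EM, §4] to forget the punctures is unnecessary.

**Corollary 1.** *Every finite-index subgroup $\Delta\le\mathrm{SL}_2(\mathbb Z)$ is the Veech group of a closed square-tiled surface of genus at least two, with no marked points.*

*Proof.* Take $H$ as above. If $fcf^{-1}\in H$ for some $f$, then $e=1$ and $\lambda_{v_f}$ vanishes in $N/H$, contradicting (2). So the cover defined by $H$ is ramified at every puncture.

After filling in, the punctures are therefore exactly the cone points of the closed translation surface. In particular, its genus is at least two. Affine maps preserve the set of cone points, so the closed and punctured surfaces have the same affine group. By [S1], its group of derivatives is $\mathcal V(H)=\Delta$. ∎

**Corollary 2** ([EM, Theorem 1.1 and Proposition 4.1]). *Every irreducible algebraic curve over $\overline{\mathbb Q}$ is birational over $\mathbb C$ to a Teichmüller curve in some $\mathcal M_g$.*

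*Proof.* We use two standard results. Let $\mathbb H$ be the upper half-plane and put $J=\mathrm{diag}(-1,1)$.

- By Belyi's theorem [Be], the given curve is birational over $\mathbb C$ to $\mathbb H/\Gamma$ for some finite-index subgroup $\Gamma\le\mathrm{SL}_2(\mathbb Z)$.
- A closed translation surface of genus $g\ge2$ whose Veech group $\Delta$ is a lattice generates a Teichmüller curve in $\mathcal M_g$ with normalization $\mathbb H/(J\Delta J^{-1})$ [HS, §2.4.3].

Apply Corollary 1 to $\Delta=J^{-1}\Gamma J$. ∎
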